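\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rems}[thm]{\textbf{Remarks}}

\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\,\mathrm{d}}

\begin{document}

\title[Steady plane flows at large Reynolds numbers]{On the existence of steady plane Navier--Stokes flows past an obstacle at large Reynolds numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35Q30, 76D05, 35R35}
\keywords{Stationary Navier--Stokes equations, exterior domain, Stokes paradox, net force, obstacle problem}

\begin{abstract}
We construct steady Navier--Stokes flows past a compact obstacle in the plane, with the no-slip condition and a prescribed velocity at infinity, at arbitrarily large Reynolds numbers. Existence had been known only in the small Reynolds number range of Finn and Smith (1967). The obstacle contains any given bounded set, but its shape is determined by the construction; the problem for a prescribed obstacle is not solved here. The argument combines a resolvent approximation with prescribed net force, a free boundary problem for the stream function, and a bound of the velocity at infinity by the net force.
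\end{abstract}

\maketitle

\section{Introduction}

Let $K\subset\R^2$ be a compact set with connected complement $\Omega$. We study the stationary Navier--Stokes equations
\begin{equation*}
\begin{aligned}
-\Delta u+u\cdot\nabla u+\nabla p=0,\quad \operatorname{div}u&=0 &&\text{in }\Omega,\\
u&=0 &&\text{on }\partial\Omega,\\
u&\to u_\infty &&\text{as }|x|\to\infty,
\end{aligned}
\tag{1.1}
\end{equation*}
for a given vector $u_\infty\neq0$. The viscosity is one. Thus, if $K$ contains a disk of radius $\rho$, the Reynolds number of the flow is at least $|u_\infty|\rho$. A solution with $\nabla u\in L^2$ is called a \textit{D-solution}.

Leray \cite{Leray} constructed D-solutions by exhausting $\Omega$ with bounded domains, but he could not verify the last condition in (1.1). In the plane the Dirichlet integral does not control the value at infinity, and the Stokes linearization of (1.1) has no solution at all. This is the Stokes paradox \cite{CF}. After the works of Gilbarg and Weinberger \cite{GW} and Amick \cite{Amick}, it is now known that some limit always exists.

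\begin{thm}[Limit of D-solutions {\cite[Theorem 1.2]{KPR19}}]
Let $u$ be a D-solution of the stationary Navier--Stokes equations outside a disk in $\R^2$. Then $u$ converges uniformly to a constant vector as $|x|\to\infty$.
\end{thm}

For Leray's solutions this limit has been identified with $u_\infty$ at small Reynolds numbers \cite{KR22}. In that range the problem is well understood.

\begin{thm}[Small Reynolds numbers \cite{FS2}, \cite{KR21}]
Let $\Omega$ be an exterior domain with smooth boundary. There exists $\varepsilon>0$ such that (1.1) has a unique D-solution whenever $0<|u_\infty|<\varepsilon$.
\end{thm}

Existence at large Reynolds numbers is one of the eleven problems listed by Yudovich \cite{Yud}; see the survey \cite{KR23}. Leray's solutions are non-trivial \cite{Amick}, \cite{KPR21}, but their limits are not even known to be different from zero. The closest result to ours is due to Galdi \cite{Galdi}. For a symmetric obstacle he proved solvability for an unbounded set of $u_\infty$, \textit{under the assumption} that the problem with $u_\infty=0$ has no non-trivial symmetric D-solution. This assumption has not been verified. Guillod, Korobkov and Ren \cite{GKR} solved the problem in the whole plane, with a body force in place of the obstacle, when $u_\infty$ is large compared with the force. Their velocity estimates are developed further in \cite{KZ}.

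To our knowledge, no solution of (1.1) at arbitrarily large Reynolds numbers was known for any choice of obstacles. In particular, it was not excluded that steady plane flows past bodies cease to exist above some universal Reynolds number. We show that there is no such threshold.

Abe \cite{Abe} proved that the Stokes semigroup is bounded on $L^\infty$ in two-dimensional exterior domains. He sends the resolvent parameter $\lambda$ to zero and argues by contradiction, with the Stokes paradox as a Liouville theorem. The information at infinity is recovered by evaluating the solution at a fixed point. For data tending to $f_\infty$, this ties $f_\infty$ to the net force:
\begin{align*}
f_\infty=\frac1{4\pi}\lim_{\lambda\to0}\log\sqrt\lambda\int_{\partial\Omega}Tn\dd s, \tag{1.2}
\end{align*}
where $T$ is the stress tensor. A formula of this type goes back to \cite{FS1}. We borrow the resolvent approximation for the nonlinear problem. We prescribe the net force, and we let both the velocity at infinity and the obstacle be unknowns.

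Set $H=\{x_2>0\}$ and $B_r=\{|x|<r\}$. A vector field $u$ is called \textit{symmetric} if $u_1$ is even and $u_2$ is odd in $x_2$. Our main result reads as follows.

\begin{thm}[Existence at every Reynolds number]
Let $\mathcal R>0$ and $\rho>0$. There exists a compact set $K\supset B_\rho$, symmetric about the $x_1$-axis and with connected complement $\Omega$, with the following properties.

\noindent
(i) The problem (1.1) with $u_\infty=\mathcal Re_1$ has a symmetric D-solution $(u,p)\in C^\infty(\Omega)$. The convergence at infinity is uniform. The zero extension of $u$ belongs to $W^{1,q}_{\mathrm{loc}}(\R^2)$ for all $q<\infty$, and in particular is continuous.

\noindent
(ii) The vorticity $\partial_1u_2-\partial_2u_1$ extends continuously to $\overline\Omega$ and is strictly negative in $\overline\Omega\cap H$.
\end{thm}

By a rotation, for any $u_\infty\neq0$ every bounded set is contained in an obstacle for which (1.1) is solvable. Assertion (ii) says that the skin friction does not vanish off the axis, so that the flow does not separate.

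Theorem 1.3 falls short of Yudovich's problem, in which $K$ is given in advance. Our obstacle depends on the Reynolds number. Moreover, we do not prove that it is connected, or that its boundary is smooth at every point. What is known about its geometry is collected in Remarks 3.6.

Let us explain the construction. We write $u=\nabla^\perp\psi=(\partial_2\psi,-\partial_1\psi)$ with $\psi$ odd in $x_2$. The no-slip condition $\psi=|\nabla\psi|=0$ is exactly the free boundary condition of the classical obstacle problem. We fix a function
\begin{align*}
g\in C_c^\infty(H\cap B_1),\quad g\ge0,\quad \int_Hx_2g\dd x=1,
\end{align*}
and consider, for $M\ge1$ and $0<\lambda\le1$, the resolvent problem
\begin{equation*}
\begin{aligned}
\lambda\zeta-\Delta\zeta+\nabla^\perp\psi\cdot\nabla\zeta&=Mg &&\text{in }H,\\
\Delta\psi=\zeta1_{\{\psi>0\}},\quad\psi&\ge0 &&\text{in }H,\\
\psi=\zeta&=0 &&\text{on }\partial H,\\
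\zeta\to0,\quad\nabla^\perp\psi&\to w_\lambda e_1 &&\text{as }|x|\to\infty.
\end{aligned}
\tag{1.3}
\end{equation*}
Here $-\zeta$ is the vorticity of the fluid, continued into the obstacle $\{\psi=0\}$, and $2M$ will be the net force. The unknown number $w_\lambda$ is fixed by the normalization
\begin{align*}
\int_{H\cap B_4}\psi\dd x=1. \tag{1.4}
\end{align*}
For $\lambda=0$, a solution of (1.3) is a Navier--Stokes flow with the no-slip condition, provided that $g$ is supported inside the obstacle. The advantage over (1.1) is that $\zeta$ has a sign.

The key estimate is a nonlinear counterpart of (1.2). Testing the first equation with the polar angle around the origin, we obtain
\begin{align*}
w_\lambda^2\le u_1(0)^2+CM(1+w_\lambda). \tag{1.5}
\end{align*}
This bounds $w_\lambda$ uniformly as $\lambda\to0$. The limit flow is non-trivial by (1.4). Its velocity at infinity, denoted by $w$, may differ from $\lim w_\lambda$, but it is positive, because a form of the Stokes paradox holds when $\zeta$ has a sign. The behavior of the pressure then shows that the obstacle is bounded. Finally, a large net force brings the fluid to rest wherever $\psi/x_2$ stays bounded. This places the support of $g$ inside the obstacle, and it contradicts (1.4) unless $w\to\infty$ as $M\to\infty$.

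Several ingredients have precedents. Treating the wall as an unknown in order to avoid separation is reminiscent of inverse methods in boundary layer theory \cite{CM}. The inequality (1.5) is a variant of the first basic velocity estimate of \cite{GKR}. The treatment of the pressure is that of \cite{GW}. Regarding $\zeta/x_2$ as a function on $\R^4$ is a device from the theory of vortex pairs \cite{Yang}.

Section 2 contains the solution of (1.3)--(1.4) and the estimates which are uniform in $\lambda$. In Section 3 we pass to the limit and prove Theorem 1.3.

\section{The resolvent problem with a free boundary}

We write $B_r^+=B_r\cap H$, and $\|\cdot\|_q$ for the norm of $L^q(H)$. The Green operator of $-\Delta$ in $H$ with the Dirichlet condition is denoted by $G$. The functions $\psi$, $\zeta$ and $g$ are extended to $\R^2$ as odd functions of $x_2$. Unless stated otherwise, $C$ depends only on $g$.

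\begin{lem}[Obstacle problem]
Let $A,\kappa>0$ and let $\zeta$ be a measurable function with $0\le\zeta\le Ae^{-\kappa|x|}$ in $H$.

\noindent
(i) For each $w\ge0$ there is a unique function $\psi=\psi[w,\zeta]$ such that
\begin{align*}
\psi=wx_2-G\mu\ge0,\qquad\mu=\zeta1_{\{\psi>0\}}\quad\text{in }H. \tag{2.1}
\end{align*}
(ii) There is exactly one $w$ for which (1.4) holds. For this $w$,
\begin{align*}
w+\|\nabla\psi\|_\infty\le C\big(1+\|\zeta\|_1^{1/2}\|\zeta\|_\infty^{1/2}\big). \tag{2.2}
\end{align*}
(iii) For fixed $A$ and $\kappa$, the map from $\zeta$ to the normalized $\psi$ is continuous from $L^2(H)$ to $C^1_{\mathrm{loc}}(\R^2)$.
\end{lem}

\begin{proof}
By Hardy's inequality, the functional
\begin{align*}
\int_H\Big(\frac12|\nabla\varphi|^2-\zeta\varphi\Big)\dd x
\end{align*}
has a unique minimizer on the closed convex set $\{\varphi\in\dot H^1_0(H)\mid\varphi\le wx_2\}$. Set $\psi=wx_2-\varphi$ and $\mu=-\Delta\varphi$. We use the standard theory of this problem \cite{KS}. Since $wx_2$ is harmonic, the Lewy--Stampacchia inequality gives $0\le\mu\le\zeta$. The minimizer is characterized by
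\begin{align*}
\varphi=G\mu,\quad0\le\mu\le\zeta,\quad\psi\ge0,\quad(\zeta-\mu)\psi=0. \tag{2.3}
\end{align*}
As $\psi\in W^{2,q}_{\mathrm{loc}}$, we have $\nabla^2\psi=0$ a.e. on $\{\psi=0\}$. So (2.3) is equivalent to (2.1), and (i) follows.

The bound $|\nabla_xG(x,y)|\le C|x-y|^{-1}$ for the Green function yields
\begin{align*}
\|G\mu/x_2\|_\infty+\|\nabla G\mu\|_\infty\le C\|\zeta\|_1^{1/2}\|\zeta\|_\infty^{1/2}. \tag{2.4}
\end{align*}
Let $w_j\to w$, and let $\zeta_j\to\zeta$ in $L^2$ with $0\le\zeta_j\le Ae^{-\kappa|x|}$. Along a subsequence, $\mu_j$ converges weakly in $L^2$ and $\psi[w_j,\zeta_j]$ converges in $C^1_{\mathrm{loc}}$. The limit satisfies (2.3). By uniqueness, $\psi[w,\zeta]$ is continuous in $(w,\zeta)$.

The function $w\mapsto\int_{B_4^+}\psi[w,\zeta]\dd x$ is thus continuous. It vanishes at $w=0$ and tends to infinity by (2.4). By the comparison principle, $\psi[w,\zeta]$ is non-increasing in $\zeta$. Hence
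\begin{align*}
\psi[tw,\zeta]\ge\psi[tw,t\zeta]=t\psi[w,\zeta],\quad t>1,
\end{align*}
and the function is strictly increasing where it is positive. This gives a unique $w$ with (1.4), and (2.2) follows from (2.4). Assertion (iii) follows from the boundedness and uniqueness of $w$.
\end{proof}

\begin{lem}[Existence]
For $M\ge1$ and $0<\lambda\le1$, the problem (1.3)--(1.4) has a solution. It satisfies (2.1) with $w=w_\lambda$. Moreover $\zeta\in C^2(\R^2)$, $\zeta\ge0$ in $H$, and $\zeta$ and $\nabla\zeta$ decay exponentially.
\end{lem}

\begin{proof}
Put $\langle x\rangle=(1+|x|^2)^{1/2}$. Let $\mathcal C$ be the closed convex set of all $\zeta\in L^2(H)$ such that
\begin{align*}
0\le\zeta\le\frac M\lambda\|g\|_\infty,\qquad\|\zeta\|_1\le\frac M\lambda\|g\|_1,\qquad\zeta\le Ae^{-\kappa\langle x\rangle}.
\end{align*}
For $\zeta\in\mathcal C$, let $\psi$ be the normalized solution from Lemma 2.1 and let $u=\nabla^\perp\psi$. By (2.2), $|u|\le U$ with a constant $U$ independent of $A$ and $\kappa$. We choose $\kappa$ so that $\kappa^2+\kappa U\le\lambda/2$. We then choose $A$ so that $\lambda Ae^{-\kappa\langle x\rangle}\ge2Mg$.

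The Lax--Milgram theorem gives a unique $\tilde\zeta\in H^1_0(H)$ with
\begin{align*}
\lambda\tilde\zeta-\Delta\tilde\zeta+u\cdot\nabla\tilde\zeta=Mg.
\end{align*}
Both $M\|g\|_\infty/\lambda$ and $Ae^{-\kappa\langle x\rangle}$ are supersolutions. So $\tilde\zeta$ satisfies the pointwise bounds in the definition of $\mathcal C$. Its odd extension solves the same equation in $\R^2$, and $u$ is H\"older continuous. Hence $\tilde\zeta\in C^2(\R^2)$, and $\nabla\tilde\zeta$ decays exponentially by local estimates. Integration over $H$ gives
\begin{align*}
\lambda\int_H\tilde\zeta\dd x+\int_\R\partial_2\tilde\zeta(x_1,0)\dd x_1=M\|g\|_1. \tag{2.5}
\end{align*}
Since $\partial_2\tilde\zeta\ge0$ on $\partial H$, we obtain $\tilde\zeta\in\mathcal C$.

The functions $\tilde\zeta$ are bounded in $H^1$ and decay uniformly, so they form a relatively compact subset of $L^2(H)$. The map $\zeta\mapsto\tilde\zeta$ is continuous by Lemma 2.1 (iii) and uniqueness for the linear problem. Schauder's theorem provides a fixed point. The last condition in (1.3) holds because $\nabla G\mu\to0$ at infinity.
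\end{proof}

In the rest of this section $(\psi,\zeta,w_\lambda)$ is a solution from Lemma 2.2, with $u=\nabla^\perp\psi$ and $\mu=\Delta\psi$. We record three facts.

First, $\psi$ is non-negative and $C^1$ in $H$, so $\nabla\psi=0$ on $\{\psi=0\}\cap H$. Therefore
\begin{align*}
\zeta\nabla\psi=\mu\nabla\psi,\qquad\zeta\mu=\mu^2\quad\text{a.e.} \tag{2.12}
\end{align*}

Second, there is an absolute constant $N_0$ such that
\begin{align*}
0\le\psi\le N_0x_2\quad\text{in }B_3^+. \tag{2.6}
\end{align*}
Indeed, $\psi1_H$ is subharmonic in $\R^2$, so (1.4) and the mean value inequality bound $\psi$ in $B^+_{7/2}$. We then compare $\psi$ with the harmonic function in $B^+_{7/2}$ which equals this bound on the arc and vanishes on the axis.

Third, for $a\in\partial H$ let $m_a(r)$ be the mean of $u_1$ over the circle $|x-a|=r$, and let $m=m_0$. The mean of $u_2$ is zero. In polar coordinates centered at $a$, put $\sigma(r)=(2\pi)^{-1}\int_0^{2\pi}\psi\sin\theta\dd\theta$. Then $m_a=\sigma'+\sigma/r$, and
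\begin{align*}
m_a'(r)=\sigma''+\frac{\sigma'}r-\frac\sigma{r^2}=\frac1\pi\int_0^\pi\mu\sin\theta\dd\theta\ge0. \tag{2.7}
\end{align*}

\begin{lem}[Net force inequality]
The inequality (1.5) holds. Moreover, uniformly for $0<\lambda\le1$,
\begin{align*}
w_\lambda+\|\nabla u\|_2+\|\nabla\zeta\|_2+\int_\R\partial_2\zeta(x_1,0)\dd x_1\le CM. \tag{2.8}
\end{align*}
\end{lem}

\begin{proof}
Testing the first equation in (1.3) with $\zeta$ gives
\begin{align*}
\lambda\|\zeta\|_2^2+\|\nabla\zeta\|_2^2=M\int_Hg\zeta\dd x. \tag{2.9}
\end{align*}
So $\|\nabla\zeta\|_2\le CM$ by Hardy's inequality. The last term in (2.8) is bounded by (2.5).

Next we test with $\varphi=G\mu=w_\lambda x_2-\psi$, which satisfies $0\le\varphi\le w_\lambda x_2$. We have $u\cdot\nabla\varphi=w_\lambda u_2$ and $u_2=\partial_1\varphi$. By (2.12), the transport term is
\begin{align*}
-w_\lambda\int_H\zeta u_2\dd x=-w_\lambda\int_H\mu\,\partial_1\varphi\dd x=-w_\lambda\int_H\nabla\varphi\cdot\nabla\partial_1\varphi\dd x=0.
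\end{align*}
The diffusion term is $\int_H\zeta\mu\dd x=\|\mu\|_2^2$, and the term with $\lambda$ is non-negative. Since $\|\nabla u\|_2=\|\mu\|_2$ by odd reflection,
\begin{align*}
\|\nabla u\|_2^2=\|\mu\|_2^2\le M\int_Hg\varphi\dd x\le Mw_\lambda. \tag{2.10}
\end{align*}

Finally we test with the polar angle $\theta\in(0,\pi)$ around the origin. This function is bounded and harmonic in $H$, and $\partial_r\theta=0$. We integrate by parts in $H\setminus B_\varepsilon$ and send $\varepsilon\to0$. As $u\cdot\nabla\theta=-\partial_r\psi/r$, we find
\begin{align*}
\lambda\int_H\zeta\theta\dd x+\pi\int_{-\infty}^0\partial_2\zeta(x_1,0)\dd x_1+\int_H\mu\,\frac{\partial_r\psi}r\dd x=M\int_Hg\theta\dd x.
\end{align*}
The first two terms are non-negative, and the right-hand side is at most $CM$. To evaluate the third term, note that $\partial_r\psi=u_1\sin\theta-u_2\cos\theta$. Hence $|\partial_r\psi-m(r)\sin\theta|\le|u-m(r)e_1|$. By (2.7),
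\begin{align*}
\int_H\mu\,\frac{m(r)\sin\theta}r\dd x=\pi\int_0^\infty mm'\dd r=\frac\pi2\big(w_\lambda^2-u_1(0)^2\big).
\end{align*}
By Wirtinger's inequality on circles and (2.10), the remainder is at most
\begin{align*}
\|\mu\|_2\,\Big\|\frac{u-me_1}r\Big\|_2\le\|\mu\|_2\|\nabla u\|_2\le Mw_\lambda.
\end{align*}
This proves (1.5). Since $0\le u_1(0)\le N_0$ by (2.6), we get $w_\lambda\le CM$. Then (2.10) gives $\|\nabla u\|_2\le CM$.
\end{proof}

The next lemma shows that a large net force stops the fluid. It is essential that it involves a bound on $\psi$ only, and none on $u$.

\begin{lem}[Stagnant core]
Let $1\le r<r'$ and $N>0$. There exists $M_0=M_0(r,r',N)$, independent of $\lambda$, such that if $M\ge M_0$ and $\psi\le Nx_2$ in $B_{r'}^+$, then $\psi=0$ in $B_r$.
\end{lem}

\begin{proof}
In this proof, constants may depend on $r$, $r'$ and $N$. Set $W=\zeta/M$. For test functions $\varphi$ vanishing on the axis, an integration by parts in the transport term gives
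\begin{align*}
\int_H\big\{\nabla W\cdot\nabla\varphi+\psi(\partial_2W\partial_1\varphi-\partial_1W\partial_2\varphi)+\lambda W\varphi\big\}\dd x=\int_Hg\varphi\dd x. \tag{2.11}
\end{align*}
With $\varphi=g$, Hardy's inequality yields $\|g\|_2^2\le C\|\nabla W\|_2$. By (2.9), we obtain
\begin{align*}
\int_HgW\dd x\ge\|\nabla W\|_2^2\ge c>0.
\end{align*}

We substitute $W=x_2V$ and $\varphi=x_2\phi$ with $\phi\ge0$ into (2.11). This gives
\begin{align*}
\int_H\Big\{\nabla V\cdot\nabla\phi+\psi(\partial_2V\partial_1\phi-\partial_1V\partial_2\phi)+\frac\psi{x_2}(V\partial_1\phi-\phi\,\partial_1V)+\lambda V\phi\Big\}x_2^2\dd x\ge0.
\end{align*}
We regard $V$ as a function of $(x_1,Y)\in\R\times\R^3$ with $x_2=|Y|$ and $\partial_2=|Y|^{-1}Y\cdot\nabla_Y$. It is locally Lipschitz, since $W$ is odd and $C^2$. The measure $x_2^2\dd x$ becomes a multiple of the Lebesgue measure on $\R^4$. The form above is invariant under rotations of $Y$, so by averaging the inequality holds for all non-negative test functions on $\R^4$.

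Thus $V$ is a non-negative supersolution of an equation in divergence form. The symmetric part of its leading matrix is the identity. In the ball of radius $r'$, all coefficients are bounded in terms of $N$ and $r'$. Let $r''=(r+r')/2$. The weak Harnack inequality \cite[Theorem 8.18]{GT} and a covering argument show that the infimum of $V$ over the ball of radius $r''$ dominates a constant multiple of its $L^1$-norm there. Since $g\le Cx_2$,
\begin{align*}
\inf_{B^+_{r''}}V\ge c\int_{B_1^+}x_2W\dd x\ge c'\int_HgW\dd x\ge c_0>0.
\end{align*}
In other words, $\zeta\ge c_0Mx_2$ in $B^+_{r''}$.

Put $b=\beta x_2(|x|-r)_+^2$ with $\beta=N(r''-r)^{-2}$. Then $\Delta b\le8\beta x_2$ in $H$, and $\psi\le b$ on $\partial B^+_{r''}$. Suppose that $c_0M\ge8\beta$. On $\{\psi>b\}\cap B^+_{r''}$ we have $\Delta\psi=\zeta\ge\Delta b$. By the maximum principle this set is empty. Hence $\psi=0$ in $B_r$.
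\end{proof}

\section{The limit flow}

We fix $M\ge\max\{1,M_0(2,3,N_0)\}$. By (2.6) and Lemma 2.4, the solutions of Lemma 2.2 satisfy $\psi=0$ in $B_2$ for all $0<\lambda\le1$.

\begin{prop}
There is a sequence $\lambda_k\to0$ such that the corresponding solutions $(\psi_k,\zeta_k)$ converge in $C^1_{\mathrm{loc}}(\R^2)$ to a pair $(\psi,\zeta)$ with the following properties. Both functions are odd in $x_2$ and belong to $W^{2,q}_{\mathrm{loc}}(\R^2)$ for all $q<\infty$. With $u=\nabla^\perp\psi$,
\begin{equation*}
-\Delta\zeta+u\cdot\nabla\zeta=Mg,\qquad\Delta\psi=\mu=\zeta1_{\{\psi\neq0\}}\quad\text{in }\R^2. \tag{3.1}
\end{equation*}
Moreover $\psi\ge0$ and $\zeta>0$ in $H$, $\psi=0$ in $B_2$, (1.4) holds, and
\begin{align*}
\sup_{r>0}m(r)+\|\nabla u\|_2+\|\nabla\zeta\|_2+\int_\R\partial_2\zeta(x_1,0)\dd x_1\le CM. \tag{3.2}
\end{align*}
\end{prop}

\begin{proof}
By (2.1) and (2.8), $|\psi_k|\le CM|x_2|$, and $\zeta_k$ is bounded in $H^1_{\mathrm{loc}}$, hence in $L^q_{\mathrm{loc}}$. Elliptic regularity bounds first $\psi_k$ and then $\zeta_k$ in $W^{2,q}_{\mathrm{loc}}$. So a subsequence converges in $C^1_{\mathrm{loc}}$.

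On the open set $\{\psi\neq0\}$ we obtain $\Delta\psi=\zeta$ by locally uniform convergence. On $\{\psi=0\}$ we have $\Delta\psi=0$ a.e. This gives (3.1). The bound (3.2) follows from (2.7), (2.8) and lower semicontinuity. Since $g\not\equiv0$, the strong maximum principle gives $\zeta>0$ in $H$.
\end{proof}

The identities (2.12) and (2.7) remain valid for the limit. In particular $m$ is non-decreasing, and
\begin{align*}
w=\lim_{r\to\infty}m(r)
\end{align*}
exists and is finite.

\begin{lem}[Stokes paradox]
We have $w>0$.
\end{lem}

\begin{proof}
We have $m(0)=0$. If $w=0$, then $m\equiv0$, and (2.7) implies $\mu\equiv0$. So $\psi$ is harmonic in $\R^2$ and vanishes in $B_2$. Hence $\psi\equiv0$, which contradicts (1.4).
\end{proof}

We now introduce the pressure, inside the obstacle as well as outside. Let
\begin{align*}
f(x)=-Me_1\int_{|x_2|}^\infty g(x_1,s)\dd s.
\end{align*}
This field is supported in $B_1$, and $\partial_1f_2-\partial_2f_1=-Mg$. By (3.1), the continuous field $\nabla^\perp\zeta+\zeta\nabla\psi+f$ is curl-free. So it equals $\nabla\Phi$ for some $\Phi\in C^1(\R^2)$. We put $p=\Phi-|u|^2/2$. Since $u\cdot\nabla u=\nabla|u|^2/2-\mu\nabla\psi$, (2.12) gives
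\begin{align*}
\nabla p=\nabla^\perp\zeta-u\cdot\nabla u+f\quad\text{a.e. in }\R^2. \tag{3.3}
\end{align*}

\begin{lem}[Limit on the axis]
The pressure $p$ converges uniformly to a constant as $|x|\to\infty$, and $u_1(x_1,0)\to w$ as $x_1\to\pm\infty$.
\end{lem}

\begin{proof}
We follow \cite{GW}. Let $S$ be a circle of radius $r$ which does not meet $B_1$, with normal $n$ and arc length $s$. The function $\nabla^\perp\zeta\cdot n$ is a tangential derivative. Since $\operatorname{div}u=0$, we have $(u\cdot\nabla u)\cdot n=u_2\partial_su_1-u_1\partial_su_2$. By (3.3) and Wirtinger's inequality, the mean $\bar p(r)$ of $p$ over $S$ satisfies
\begin{align*}
|\bar p'(r)|=\frac1{\pi r}\Big|\int_Su_1\partial_su_2\dd s\Big|\le\frac1{2\pi}\int_S|\nabla u|^2\dd s\quad\text{for a.e. }r.
\end{align*}
We use this in two ways. The means over circles centered at the origin converge to a constant $p_\infty$. Also, the difference between $p(x)$ and the mean of $p$ over the disk $B(x,|x|/2)$ tends to zero as $|x|\to\infty$.

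Let $D_R=\{R/2<|x|<2R\}$. By (3.2) and Wirtinger's inequality, $\|u\|_{L^2(D_R)}=O(R)$. Hence
\begin{align*}
\|\nabla p\|_{L^1(D_R)}\le CR\|\nabla\zeta\|_{L^2(D_R)}+\|u\|_{L^2(D_R)}\|\nabla u\|_{L^2(D_R)}=o(R).
\end{align*}
Poincar\'e's inequality gives $R^{-2}\int_{D_R}|p-p_\infty|\dd x\to0$. Taking $R=|x|$, we conclude that $p(x)\to p_\infty$.

On the axis $\zeta=0$, so $\partial_1\Phi=\partial_2\zeta$ for $|x_1|>1$. This function is integrable by (3.2). Thus $u_1^2=2(\Phi-p)$ has limits along the axis as $x_1\to\pm\infty$. So does $u_1$, which is non-negative there. Since $\nabla u\in L^2$, there are radii $r_j\to\infty$ with $\int_{|x|=r_j}|\nabla u|\dd s\to0$. On these circles $u\to we_1$ uniformly. Hence both limits equal $w$.
\end{proof}

\begin{lem}[Boundedness of the obstacle]
We have $\psi(x)/x_2\to w$ uniformly as $|x|\to\infty$ in $H$. Moreover $\psi\le wx_2$ in $H$.
\end{lem}

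\begin{proof}
For $a=(a_1,0)$ and $r>0$, we set
\begin{align*}
\chi_{a,r}(\xi)=r^{-1}\psi(a+r\xi)-m_a(r)\xi_2.
\end{align*}
We claim that
\begin{align*}
\chi_{a,r}\to0\quad\text{in }W^{2,3/2}(B_2)\quad\text{as }|a|+r\to\infty. \tag{3.4}
\end{align*}
The function $\chi_{a,r}$ is odd in $\xi_2$, and its gradient has mean zero on the unit circle. By Poincar\'e's inequality it suffices to estimate $\nabla^2\chi_{a,r}$ in $L^{3/2}(B_2)$.

Fix $L>0$. The points $\xi\in B_2$ with $|a+r\xi|>L$ contribute at most $C\|\nabla u\|_{L^2(|x|>L)}$. There are other points only if $|a|\le2r+L$, in which case $r\to\infty$. They fill a set of area at most $\pi L^2/r^2$, and by H\"older's inequality they contribute at most $C(L/r)^{1/3}\|\nabla u\|_2$. Since $L$ is arbitrary, (3.4) follows.

The space $W^{2,3/2}(B_2)$ embeds into the continuous functions. Evaluating (3.4) at $\xi=e_2$, we get
\begin{align*}
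\frac{\psi(a_1,r)}r-m_a(r)\to0\quad\text{as }|a|+r\to\infty. \tag{3.5}
\end{align*}
The mean of $\partial_2\chi_{a,r}$ over the circle $|\xi+a/r|=1$ is $m(r)-m_a(r)$. By (3.4) and the trace inequality, $m_a(r)\to w$ as $r\to\infty$, uniformly for $a$ in bounded sets. By (2.7) it follows that
\begin{align*}
u_1(a)\le m_a(r)\le w\quad\text{for all }a\text{ and }r.
\end{align*}
Lemma 3.3 now shows that $m_a(r)\to w$ as $|a|\to\infty$, uniformly in $r$. Together with (3.5), this proves the first assertion. The second follows from the maximum principle for the subharmonic function $\psi-(w+\varepsilon)x_2$ in large half disks.
\end{proof}

\begin{lem}[Large velocity]
Let $N>0$. If also $M\ge M_0(4,5,N+1)$, then $w>N$.
\end{lem}

\begin{proof}
Suppose on the contrary that $w\le N$. By Lemma 3.4, $\psi\le Nx_2$ in $H$. The functions $\psi_k$ vanish on the axis and converge in $C^1_{\mathrm{loc}}$. So $\psi_k\le(N+1)x_2$ in $B_5^+$ for large $k$. Lemma 2.4 implies that $\psi_k=0$ in $B_4$. This contradicts (1.4).
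\end{proof}

\begin{proof}[Proof of Theorem 1.3]
We take $M$ so large that Lemma 3.5 applies with $N=\mathcal R\rho$, and set
\begin{align*}
K=\{x\in\R^2\mid\psi(x)=0,\ \nabla\psi(x)=0\},\qquad\Omega=\R^2\setminus K.
\end{align*}
The set $K$ is closed and symmetric, and it contains $B_2$. It is bounded by Lemmas 3.2, 3.3 and 3.4. Off the axis, $K$ coincides with $\{\psi=0\}$.

Since $\psi$ is subharmonic in $H$ and vanishes on the axis, every component of $\{\psi>0\}\cap H$ is unbounded. So it meets the exterior of a large disk, which is a connected subset of $\Omega$. The same holds in the lower half plane, and each point of $\Omega$ on the axis has a neighborhood contained in $\Omega$. Hence $\Omega$ is connected.

In $\Omega$ we have $g=0$, $f=0$ and $\Delta\psi=\zeta$. By (3.1) and elliptic regularity, $\psi$ and $\zeta$ are smooth there, and $\Delta u=\nabla^\perp\zeta$. Thus (3.3) is the Navier--Stokes equation in $\Omega$. The field $u$ belongs to $W^{1,q}_{\mathrm{loc}}(\R^2)$ and vanishes on $K$, and $\nabla u\in L^2$ by (3.2). By Theorem 1.1, $u$ has a uniform limit at infinity, which must be $we_1$. The vorticity in $\Omega$ is $-\zeta$. This function is continuous in $\R^2$ and negative in $H$.

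It remains to rescale. With $t=\mathcal R/w$, the pair $tu(tx)$, $t^2p(tx)$ solves (1.1) with $u_\infty=\mathcal Re_1$ outside $t^{-1}K$. This obstacle contains the disk of radius $2w/\mathcal R>\rho$. Both (i) and (ii) are proved.
\end{proof}

\begin{rems}
(i) Before rescaling, the net force on the obstacle is $2Me_1$. Indeed, let $T=\nabla u+{}^t\nabla u-pI$. By (3.3),
\begin{align*}
\operatorname{div}(T-u\otimes u)=\nabla^\perp(\mu-\zeta)-f\quad\text{in }\R^2,
\end{align*}
and $\mu-\zeta$ vanishes in $\Omega$. So the momentum flux through a smooth simple closed curve in $\Omega$ is $-\int f\dd x=2Me_1$ if the curve encloses $B_2$, and is zero otherwise. If $K$ has parts which can be separated from $B_2$ by such a curve, they carry no force.

\noindent
(ii) In $H$, the function $\psi$ solves the classical obstacle problem with the positive $C^1$ right-hand side $\zeta$. By Caffarelli's theorem \cite{Caf}, $\partial K\cap H$ is a $C^1$ curve near each of its points at which $K$ has positive upper density. We do not exclude singular points, or components of $K$ other than the one containing $B_2$.

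\noindent
(iii) Since the limit at infinity is uniform and different from zero, the flows of Theorem 1.3 have the asymptotic behavior of the Oseen equations, by the theorem of Sazonov \cite{Saz}. They thus belong to the same class as the solutions of Finn and Smith.
\end{rems}

\begin{thebibliography}{99}

\bibitem{Abe} K. Abe, On the large time $L^\infty$-estimates of the Stokes semigroup in two-dimensional exterior domains, arXiv preprint, December 2019.

\bibitem{Amick} C. J. Amick, On Leray's problem of steady Navier--Stokes flow past a body in the plane, Acta Math. 161 (1988), 71--130.

\bibitem{Caf} L. A. Caffarelli, The regularity of free boundaries in higher dimensions, Acta Math. 139 (1977), 155--184.

\bibitem{CM} D. Catherall and K. W. Mangler, The integration of the two-dimensional laminar boundary-layer equations past the point of vanishing skin friction, J. Fluid Mech. 26 (1966), 163--182.

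\bibitem{CF} I-D. Chang and R. Finn, On the solutions of a class of equations occurring in continuum mechanics, with application to the Stokes paradox, Arch. Rational Mech. Anal. 7 (1961), 388--401.

\bibitem{FS1} R. Finn and D. R. Smith, On the linearized hydrodynamical equations in two dimensions, Arch. Rational Mech. Anal. 25 (1967), 1--25.

\bibitem{FS2} R. Finn and D. R. Smith, On the stationary solutions of the Navier--Stokes equations in two dimensions, Arch. Rational Mech. Anal. 25 (1967), 26--39.

\bibitem{Galdi} G. P. Galdi, On the existence of symmetric steady-state solutions to the plane exterior Navier--Stokes problem for arbitrary large Reynolds number, in: Advances in Fluid Dynamics, Quad. Mat. 4 (1999), 1--25.

\bibitem{GT} D. Gilbarg and N. S. Trudinger, Elliptic Partial Differential Equations of Second Order, 2nd ed., Springer, 1983.

\bibitem{GW} D. Gilbarg and H. F. Weinberger, Asymptotic properties of steady plane solutions of the Navier--Stokes equations with bounded Dirichlet integral, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) 5 (1978), 381--404.

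\bibitem{GKR} J. Guillod, M. Korobkov and X. Ren, Existence and uniqueness for plane stationary Navier--Stokes flows with compactly supported force, Comm. Math. Phys. 397 (2023), 729--762.

\bibitem{KS} D. Kinderlehrer and G. Stampacchia, An Introduction to Variational Inequalities and Their Applications, Academic Press, 1980.

\bibitem{KPR19} M. Korobkov, K. Pileckas and R. Russo, On convergence of arbitrary D-solution of steady Navier--Stokes system in 2D exterior domains, Arch. Ration. Mech. Anal. 233 (2019), 385--407; arXiv:1802.04656.

\bibitem{KPR21} M. Korobkov, K. Pileckas and R. Russo, Leray's plane steady state solutions are nontrivial, Adv. Math. 376 (2021), 107451.

\bibitem{KR21} M. Korobkov and X. Ren, Uniqueness of plane stationary Navier--Stokes flow past an obstacle, Arch. Ration. Mech. Anal. 240 (2021), 1487--1519.

\bibitem{KR22} M. Korobkov and X. Ren, Leray's plane stationary solutions at small Reynolds numbers, J. Math. Pures Appl. 158 (2022), 71--89.

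\bibitem{KR23} M. Korobkov and X. Ren, Stationary solutions to the Navier--Stokes system in an exterior plane domain: 90 years of search, mysteries and insights, J. Math. Fluid Mech. 25 (2023), 55.

\bibitem{KZ} M. Korobkov and Z. Zhuang, Sharp basic velocity estimates for the plane steady Navier--Stokes equations through vorticity, arXiv:2609.30844.

\bibitem{Leray} J. Leray, \'Etude de diverses \'equations int\'egrales non lin\'eaires et de quelques probl\`emes que pose l'hydrodynamique, J. Math. Pures Appl. 12 (1933), 1--82.

\bibitem{Saz} L. I. Sazonov, On the asymptotic behavior of the solution of the two-dimensional stationary problem of the flow past a body far from it, Math. Notes 65 (1999), 202--207.

\bibitem{Yang} J. Yang, Existence and asymptotic behavior in planar vortex theory, Math. Models Methods Appl. Sci. 1 (1991), 461--475.

\bibitem{Yud} V. I. Yudovich, Eleven great problems of mathematical hydrodynamics, Mosc. Math. J. 3 (2003), 711--737.

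\end{thebibliography}

\end{document}
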